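\documentclass[11pt]{article}
\usepackage{hyperref}
\usepackage{mathpazo}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\coAM}{\mathsf{coAM}}
\newcommand{\coNPpoly}{\mathsf{coNP/poly}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\EQ}{\mathrm{EQ}}
\newcommand{\URF}{\mathrm{URF}}
\newcommand{\SAT}{\textsc{SAT}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{{\bf Uniform and Sharp Lower Bounds for Kernelization}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
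We study the assumptions behind kernelization lower bounds and the precision that these bounds can reach. The lower bounds obtained from OR-compositions have rested, since the work of Fortnow and Santhanam (2008), on the non-uniform assumption $\NP \nsubseteq \coNPpoly$. We prove that $\NP \neq \coNP$ suffices. In particular, unless $\NP=\coNP$, the $k$-\textsc{Path} problem has no polynomial kernel, and $d$-\SAT{} on $n$ variables has no kernel of size $O(n^{d-\eps})$ for $d \geq 3$. We then remove the $\eps$ from the exponent. Assuming $\NP \nsubseteq \coAM$, which also follows from the usual assumption, we show that a problem whose instances can store a table of $M$ bits cannot be compressed to $M-1$ bits. It follows that $d$-\SAT{} requires $\Omega(n^d)$ bits, and that \textsc{Independent Set} on $n$ vertices cannot be compressed to $(1-\eps)\binom{n}{2}$ bits. The same theorem gives a uniform version of Drucker's lower bound for AND-compositions. As an application, we determine the optimal kernel bit-size, up to constant factors, for coloring problems with at least three colors whose exponents were found by Jansen and Pieterse (2019) and Haviv (2026).
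\end{abstract}

\section{Introduction}

Kernelization is the study of efficient preprocessing with a guarantee on the size of the output (see, e.g.,~\cite{FLSZ19}). Given an instance of a problem together with a parameter $k$, a {\em kernel} computes in polynomial time an equivalent instance whose size is bounded in terms of $k$. A {\em compression} does the same, but may output an instance of any problem. The basic question is how small the output can be. If $\mathsf{P}=\NP$, then every problem in $\NP$ has a kernel of constant size, so lower bounds for such problems need an assumption.

The standard route to these bounds was opened by Bodlaender, Downey, Fellows, and Hermelin~\cite{BDFH09} and by Fortnow and Santhanam~\cite{FS11}, following a question of Harnik and Naor~\cite{HN10}. One first {\em composes} many instances of an $\NP$-hard problem into one instance, with a small parameter, that expresses their logical OR. One then applies the theorem of~\cite{FS11}, by which such an OR cannot be compressed unless $\NP \subseteq \coNPpoly$. Dell and van Melkebeek~\cite{DvM14} refined the method to give bounds on the degree of a polynomial kernel, and proved that $d$-\SAT{} on $n$ variables has no compression of size $O(n^{d-\eps})$ for $d\geq 3$. Drucker~\cite{Dru15} extended it to the logical AND and to randomized compressions (see also~\cite{Dell16}). A large body of lower bounds is now based on these results, e.g.,~\cite{BJK14,DLS14,DM12,HW12}.

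The method has two limitations. The first is its assumption. Kernels are uniform algorithms, yet the proofs use non-uniform advice, and so they assume $\NP \nsubseteq \coNPpoly$, which is not known to follow from $\NP \neq \coNP$. Lower bounds from a uniform assumption are known for kernels that are not allowed to increase the parameter by much~\cite{CFM11,FFHKMN20}, but we are not aware of such bounds for unrestricted kernels. The second limitation is precision. A composition pays a polynomial in the size of the composed instances, and this costs a factor of $n^\eps$ in the final bound. Thus the theorem of~\cite{DvM14} does not exclude a kernel of size $n^3/\log n$ for $3$-\SAT, and the method cannot decide whether a logarithmic factor in an upper bound is needed.

Coloring problems illustrate both points. For $q \geq 3$, the $q$-\textsc{Coloring} problem on graphs with a given vertex cover of size $k$ has a kernel with $O(k^{q-1} \log k)$ bits~\cite{JP19}, and no compression with $O(k^{q-1-\eps})$ bits unless $\NP \subseteq \coNPpoly$~\cite{JK13,JP19}. Haviv~\cite{Hav26} recently found the optimal exponents for a much wider family of constrained coloring problems. All of his lower bounds use the same assumption and lose the same $\eps$, and many of his upper bounds carry a logarithmic factor.

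\subsection{Our Contribution}

We address both limitations with one idea. If a compression has fewer possible outputs than inputs, then two inputs collide, and a collision is a short and checkable proof that the two inputs have the same answer. We use such proofs to prune the search tree of a Boolean formula.

\subsubsection{Lower Bounds from $\NP \neq \coNP$}

For a language $L$ and a positive integer $a$, let $\OR_a(L)$ be the following problem with parameter $s$: given $t=s^a$ strings of length at most $s$, decide whether at least one of them lies in $L$. The problem $\AND_a(L)$ asks whether all of them do. Our main result is the following.

\begin{theorem}\label{thm:or}
Let $L$ be an $\NP$-hard language, and let $a$ be a positive integer. If $\OR_a(L)$ has a compression of bit-size $O(t \log t)$, where $t=s^a$, then $\NP=\coNP$.
\end{theorem}

The threshold $O(t\log t)$ is the one in~\cite{DvM14}, where the conclusion is $\NP \subseteq \coNPpoly$. Existing lower bounds inherit the new conclusion with no change to their constructions. We state this for cross-compositions~\cite{BJK14}, which are defined in Section~\ref{sec:param}. Informally, a cross-composition has {\em exponent} $\gamma$ if it turns $t$ instances into one whose parameter is about $t^\gamma$.

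\begin{theorem}\label{thm:cross}
Suppose that an $\NP$-hard language OR-cross-composes into a parameterized problem $Q$ with exponent $\gamma \geq 0$. Then, for every $\beta>0$ with $\beta\gamma<1$, the problem $Q$ has no compression of bit-size $O(k^\beta)$ unless $\NP=\coNP$.
\end{theorem}

The case $\gamma=0$ rules out polynomial kernels. It applies, for example, to $k$-\textsc{Path}~\cite{BDFH09} and to \textsc{CNF-SAT} parameterized by the number of variables~\cite{FS11}, and it extends to every problem that these reduce to with a polynomial growth of the parameter. The case $\gamma=1/d$ gives the bound of~\cite{DvM14} for $d$-\SAT.

The proof of Theorem~\ref{thm:or} is short. Pruning a self-reduction tree is a classical technique from the study of sparse and selective sets~\cite{Ber78,For79,Sel79}. We add the observation that a collision between two {\em subsets} of the current level of the tree exhibits a node that can be dropped.

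\subsubsection{Sharp Lower Bounds}

Our second result replaces compositions by a notion that loses nothing. An {\em $M$-pointer} is a Boolean circuit $\Phi$ that maps each of its inputs to an element of $\{1,\ldots,M\} \cup \{\bot\}$. It {\em points to $j$} if exactly one input $y$ satisfies $\Phi(y) \neq \bot$, and this input satisfies $\Phi(y)=j$.

\begin{definition}\label{def:store}
Let $M(k)$ be a positive integer function that tends to infinity, is polynomially bounded, and is computable in time $k^{O(1)}$. A parameterized problem $Q$ {\em stores $M(k)$ bits} if there are a positive integer $c$ and an algorithm running in time $k^{O(1)}$ with the following property. Given a sufficiently large $k$, an $M(k)$-pointer $\Phi$ of size at most $k^{1/c}$, and a table $A \in \{0,1\}^{M(k)}$, it outputs an instance $I(\Phi,A)$ with parameter at most $k$. Whenever $\Phi$ points to $j$, we have $I(\Phi,A) \in Q$ if and only if $A_j=1$.
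\end{definition}

\begin{theorem}\label{thm:store}
Let $Q$ be a parameterized problem that stores $M(k)$ bits. Unless $\NP \subseteq \coAM$, it has neither a compression of bit-size $M(k)-1$ nor a randomized compression of bit-size $M(k)/400$.
\end{theorem}

Since $\coNP \subseteq \coAM \subseteq \coNPpoly$, the assumption $\NP \nsubseteq \coAM$ is uniform and follows from the usual one. We say that a problem {\em requires $\Omega(g)$ bits} if, for some $\delta>0$, it has no randomized compression of bit-size $\delta \cdot g$. The next theorem shows that the trivial encodings of two basic problems are optimal, the first up to a constant factor and the second up to lower-order terms.

\begin{theorem}\label{thm:basic}
Unless $\NP \subseteq \coAM$, the following statements hold.
\begin{enumerate}
\item For every $d \geq 3$, the $d$-\SAT{} problem on $n$ variables requires $\Omega(n^d)$ bits.
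\item For every $\eps>0$, the \textsc{Independent Set} problem on $n$ vertices has no compression of bit-size $(1-\eps)\binom{n}{2}$.
\end{enumerate}
\end{theorem}

Definition~\ref{def:store} is flexible enough to capture AND-compositions as well. This removes the advice from the main consequence of Drucker's theorem~\cite{Dru15}, which rules out polynomial kernels for problems such as \textsc{Treewidth}.

\begin{theorem}\label{thm:and}
With the conclusion $\NP \subseteq \coAM$ in place of $\NP=\coNP$, Theorem~\ref{thm:cross} holds for both OR- and AND-cross-compositions, and for randomized compressions.
\end{theorem}

The proof of Theorem~\ref{thm:store} builds on three earlier ideas. Harnik and Naor~\cite{HN10} used a compression as a hash function, and noted that a collision reveals an index that differs from a hidden one. They hide the index in a cryptographic commitment, whereas we derive it from the witness of a formula. Sivakumar~\cite{Siv99} showed that excluding one of polynomially many possibilities is enough to recover a unique witness. Finally, our treatment of randomized compressions uses statistical distance, as in~\cite{Dru15}.

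\subsubsection{Coloring Problems}

We apply these results to the problems studied in~\cite{Hav26}. Their definitions, including that of the exponent $\eta(d,\ell,q)$, appear in Section~\ref{sec:coldef}. The upper bounds in the next theorem are trivial or due to~\cite{JP19,Hav26}, and our contribution is the lower bounds.

\begin{theorem}\label{thm:col}
Let $q \geq 3$. Each problem below has a kernel with $O(g)$ bits, and requires $\Omega(g)$ bits unless $\NP \subseteq \coAM$. For every $\eps>0$, it has no compression of bit-size $O(g^{1-\eps})$ unless $\NP=\coNP$.
\begin{enumerate}
\item\label{itm:urfc} $(d,\ell,q)$-\textsc{Uniformly Rainbow Free Coloring} on $n$ vertices. With $\eta=\eta(d,\ell,q)$, here $g=n^\eta \log n$ if $\eta<d\ell$, and $g=n^\eta$ otherwise.
\item\label{itm:hyper} $q$-\textsc{Coloring} of $\ell$-uniform hypergraphs on $n$ vertices, for $\ell \geq 2$. Here $g=n^\ell$.
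\item\label{itm:cliques} $q$-\textsc{Coloring} of graphs given with $k$ vertices whose removal leaves disjoint cliques of size at most $\tau$, for $\tau \leq q$. With $\rho=\max_{1\leq \ell \leq \tau}\eta(q-\ell+1,\ell,q)$, here $g=k^\rho \log k$ if $\tau \leq 2$ or $q=3$, and $g=k^\rho$ otherwise.
\end{enumerate}
\end{theorem}

The logarithmic factors in these kernels are therefore necessary. For $\tau=1$, the theorem says that the $O(k^{q-1}\log k)$ bits of Jansen and Pieterse~\cite{JP19} are optimal. As a graph on $N$ vertices can be written in $O(N^2)$ bits, it also follows that $3$-\textsc{Coloring} parameterized by vertex cover has no kernel with $O(k)$ vertices unless $\NP \subseteq \coAM$.

\subsection{Outline}

Section~\ref{sec:prelim} contains the definitions and the known results that we use. Theorems~\ref{thm:or} and~\ref{thm:cross} are proved in Section~\ref{sec:or}, and Theorems~\ref{thm:store} and~\ref{thm:and} in Section~\ref{sec:sharp}. Section~\ref{sec:app} treats concrete problems and proves Theorems~\ref{thm:basic} and~\ref{thm:col}. Section~\ref{sec:conclude} discusses what remains open.

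\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$, and logarithms are in base $2$. Hardness for $\NP$ refers to polynomial-time many-one reductions. The size of a circuit counts its inputs and its gates, which have fan-in at most two. In $d$-\SAT, each clause has at most $d$ literals.

\subsection{Interactive Proofs}

The class $\AM$ consists of the problems that have a public-coin interactive proof with a constant number of rounds~\cite{BM88}. The error of such a proof can be made exponentially small by parallel repetition. To prove $\NP \subseteq \coAM$, it suffices to give such a proof for unsatisfiability. We need two known results. The second combines the work of Sahai and Vadhan~\cite{SV03} with the containment of statistical zero knowledge in $\AM \cap \coAM$~\cite{For87,AH91}. It uses the inequality $1/10<(1/3)^2$.

\begin{theorem}[\cite{VV86}]\label{thm:vv}
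There is a randomized polynomial-time algorithm that maps a circuit $\varphi$ with $n$ inputs to a circuit $\varphi'$ with the same inputs, such that every satisfying assignment of $\varphi'$ satisfies $\varphi$. If $\varphi$ is satisfiable, then with probability $\Omega(1/n)$ the circuit $\varphi'$ has exactly one satisfying assignment.
\end{theorem}

\begin{theorem}[\cite{SV03,For87,AH91}]\label{thm:sd}
The following promise problem lies in $\AM$. Given two circuits that sample distributions, accept if their statistical distance is at most $1/10$, and reject if it is at least $1/3$.
\end{theorem}

\subsection{Parameterized Complexity}\label{sec:param}

A {\em compression} for a parameterized problem $Q$ is a deterministic polynomial-time algorithm $C$ for which there is a language $B \subseteq \{0,1\}^*$ such that $I \in Q$ if and only if $C(I) \in B$. No restriction is placed on $B$, so every kernel is a compression. The compression has {\em bit-size} $h$ if, for all sufficiently large $k$, its output has length at most $h(k)$ on all instances with parameter at most $k$. In a {\em randomized compression}, the length bound always holds, and the equivalence holds with probability at least $2/3$ on every instance.

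A {\em linear-parameter transformation} is a polynomial-time many-one reduction that increases the parameter by at most a constant factor. If $Q$ has such a transformation to $Q'$, then a compression of bit-size $h(k)$ for $Q'$ gives one of bit-size $h(O(k))$ for $Q$. Hence lower bounds of the forms $k^{\beta-\eps}$, $\Omega(k^\beta)$, and $\Omega(k^\beta \log k)$ pass from $Q$ to $Q'$.

An equivalence relation on strings is {\em polynomial} if it is decidable in polynomial time and splits the strings of length at most $s$ into $s^{O(1)}$ classes. An {\em OR-cross-composition} of a language $L$ into $Q$ with {\em exponent} $\gamma$ consists of such a relation and a deterministic polynomial-time algorithm. The algorithm maps any $t$ equivalent strings of length at most $s$ to an instance with parameter at most $t^{\gamma+o(1)} \cdot s^{O(1)}$, which lies in $Q$ if and only if some of the strings lies in $L$. In an {\em AND-cross-composition}, the instance lies in $Q$ if and only if all of the strings lie in $L$.

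\subsection{Coloring Problems}\label{sec:coldef}

Fix $q \geq 3$. The following problems are from~\cite{Hav26} and are parameterized by the number of vertices. For a relation $R \subseteq [q]^r$, an instance of $R$-\textsc{Constrained Coloring} is a graph with a collection of $r$-tuples of vertices. It asks for a proper $q$-coloring that maps each of the tuples into $R$. In the {\em list version}, every vertex also has a list of allowed colors. The relation $R$ is {\em permutation-invariant} if it is preserved by all permutations of the colors.

For $d \leq q$, let $\URF_{d,\ell}^q$ be the permutation-invariant relation that contains every $d \times \ell$ matrix over $[q]$, except those in which all columns consist of the same $d$ distinct colors. The problem $(d,\ell,q)$-\textsc{Uniformly Rainbow Free Coloring} is the constrained coloring problem of this relation, where each column of a constraint consists of distinct vertices. Its exponent is
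\[
\eta(d,\ell,q)=
\begin{cases}
d\ell & \text{if } \ell \geq 2 \text{ and } q \geq d+2,\\
d\ell-1 & \text{if } \ell \geq 2 \text{ and } q=d+1,\\
(d-1)\ell & \text{if } \ell \geq 2 \text{ and } q=d, \text{ or if } \ell=1 \text{ and } d \geq 3,\\
2 & \text{if } \ell=1 \text{ and } d \leq 2.
\end{cases}
\]
We use the following facts, numbered as in the arXiv version of~\cite{Hav26}.

\begin{proposition}[\cite{Hav26}]\label{prop:known}
For $q \geq 3$, the following statements hold.
\begin{enumerate}
\item\label{itm:gadget} (Lemma~3.3) In a list coloring instance, one can forbid a given pair of colors on two given distinct vertices by adding $O(1)$ vertices and edges, without imposing any other restriction on the original vertices.
\item\label{itm:lists} (Lemma~3.4) For a permutation-invariant $R$, the list version of $R$-\textsc{Constrained Coloring} has a linear-parameter transformation to the ordinary version, which keeps the same tuples.
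\item\label{itm:red} (Lemmas~6.1 and~6.3) For $\ell \geq 2$, $(1,\ell,q)$-\textsc{Uniformly Rainbow Free Coloring} has a linear-parameter transformation to $q$-\textsc{Coloring} of $\ell$-uniform hypergraphs. For every $\ell \in [\tau]$, $(q-\ell+1,\ell,q)$-\textsc{Uniformly Rainbow Free Coloring} has one to the problem in Item~\ref{itm:cliques} of Theorem~\ref{thm:col}.
\item\label{itm:upper} (Theorems~5.4 and~6.4, Remarks~5.5 and~6.5) The problems in Items~\ref{itm:urfc} and~\ref{itm:cliques} of Theorem~\ref{thm:col} have kernels with $O(g)$ bits.
\end{enumerate}
\end{proposition}

\section{Lower Bounds from $\NP \neq \coNP$}\label{sec:or}

In this section, we turn a compression for the OR of an $\NP$-hard language into short proofs of unsatisfiability, and then pass to cross-compositions.

\subsection{Pruning by Collisions}

\begin{proof}[Proof of Theorem~\ref{thm:or}]
Let $C$ be the compression. Fix a positive integer $c$ such that, for all sufficiently large $s$, its outputs have length at most $c \, t \log s$. We give a nondeterministic polynomial-time algorithm that accepts exactly the unsatisfiable formulas.

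Let $\varphi$ be a formula on $n$ variables. Call a binary string $u$ of length at most $n$ {\em good} if it is a prefix of a satisfying assignment of $\varphi$. Since $L$ is $\NP$-hard, we can compute from $\varphi$ and $u$, in polynomial time, a string $x_u$ that lies in $L$ if and only if $u$ is good. Let $s \geq 2$ be a sufficiently large bound on the lengths of all the strings $x_u$, polynomial in the size of $\varphi$. Set
\[ t=s^a \qquad\text{and}\qquad T=t \cdot s^{c+1}. \]
For a set $U$ of $t$ prefixes, let $C(U)$ be the output of $C$ on the tuple $(x_u)_{u \in U}$, in lexicographic order of the prefixes. This output determines whether $U$ contains a good string.

The algorithm maintains a set $\calL$, which initially contains only the empty string. It performs the following two steps $n$ times.
\begin{enumerate}
\item Replace $\calL$ by $\{u0, u1 \mid u \in \calL\}$.
\item While $|\calL| \geq T$, guess two distinct sets $U,U' \subseteq \calL$ of size $t$. If $C(U) \neq C(U')$, reject. Otherwise, remove from $\calL$ one element of $U' \setminus U$.
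\end{enumerate}
At the end, $\calL$ consists of full assignments, and the algorithm accepts if none of them satisfies $\varphi$. The set $\calL$ always has fewer than $2T$ elements, so the running time is polynomial.

Suppose that $\varphi$ is satisfiable. We claim that, on every computation path, $\calL$ always contains a good string. This holds initially, and the first step preserves it. Consider the removal of a string $u \in U' \setminus U$ in the second step. If $u$ is not good, there is nothing to prove. If it is, then $U'$ contains a good string, and since $C(U)=C(U')$, so does $U$. That string differs from $u$, so it remains in $\calL$. This proves the claim. A path that reaches the end therefore has a satisfying assignment in $\calL$, and no path accepts.

Suppose now that $\varphi$ is unsatisfiable. Whenever $|\calL| \geq T$, the number of subsets of $\calL$ of size $t$ is at least
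\[ \binom{T}{t} \geq \Big(\frac{T}{t}\Big)^t = s^{(c+1)t} \geq 2^{c\,t\log s+1}. \]
This exceeds the number of strings of length at most $c\,t\log s$, so two of the subsets have the same output. Hence some path makes a successful guess every time, and this path accepts.

We conclude that unsatisfiability lies in $\NP$, and thus $\NP=\coNP$.
\end{proof}

\subsection{Cross-Compositions}

The passage to cross-compositions is standard. We record it in a form that is also used in Section~\ref{sec:sharp}.

\begin{lemma}\label{lemma:cross}
Suppose that $L$ OR-cross-composes into $Q$ with exponent $\gamma$, and that $Q$ has a compression of bit-size $O(k^\beta)$, where $\beta>0$ and $\beta\gamma<1$. Then, for some $a$, the problem $\OR_a(L)$ has a compression of bit-size $o(s^a)$. The same holds with AND in place of OR, and with randomized compressions in both the hypothesis and the conclusion.
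\end{lemma}

\begin{proof}
Fix $\gamma'>\gamma$ with $\beta\gamma'<1$. Given $s^a$ strings, divide them into their $s^{O(1)}$ equivalence classes. Compose each class, compress the resulting instance, and output a self-delimiting concatenation of the results. This output determines the answer for each class, and hence the overall answer. If the compression is randomized, run it $O(\log s)$ times on each class, so that with probability at least $2/3$ the majority answer is correct for all classes. The total length is at most $s^{a\beta\gamma'+O(1)}$, where the constant in the exponent does not depend on $a$. This is $o(s^a)$ when $a$ is large enough.
\end{proof}

Theorem~\ref{thm:cross} follows from Lemma~\ref{lemma:cross} and Theorem~\ref{thm:or}.

\section{Sharp Lower Bounds}\label{sec:sharp}

In this section, we prove Theorem~\ref{thm:store}. We first show that a compression lets a prover exclude one address of any pointer, and then that this suffices for proving unsatisfiability.

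\subsection{Excluding an Address}

\begin{lemma}\label{lemma:exclude}
Let $Q$ store $M=M(k)$ bits, with constant $c$ as in Definition~\ref{def:store}. Suppose that $Q$ has a compression of bit-size $M-1$ or a randomized compression of bit-size $M/400$. Then there is a constant-round public-coin protocol, whose verifier runs in time $k^{O(1)}$, with the following properties. Its input consists of a sufficiently large $k$, an $M$-pointer $\Phi$ of size at most $k^{1/c}$, and an index $j \in [M]$.
\begin{enumerate}
\item For every $\Phi$, there is an index $j$ for which some prover makes the verifier accept with probability at least $1-2^{-k}$.
\item If $\Phi$ points to $j$, then no prover makes the verifier accept with probability above $2^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the compression and $B$ its target language, and write $Z(A)=C(I(\Phi,A))$.

Suppose first that $C$ is deterministic and has bit-size $M-1$. The prover sends two tables $A$ and $A'$, and the verifier accepts if $A_j \neq A'_j$ and $Z(A)=Z(A')$. There are $2^M$ tables and only $2^M-1$ possible outputs, so two distinct tables collide. Any position $j$ at which they differ satisfies the first item. If $\Phi$ points to $j$ and $A_j \neq A'_j$, then exactly one of $Z(A)$ and $Z(A')$ lies in $B$. They are thus distinct, and the verifier rejects.

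Suppose next that $C$ is randomized and has bit-size $M/400$. Let $A$ be a uniformly random table, and let $Z=Z(A)$. For $b \in \{0,1\}$, let $P_{j,b}$ be the distribution of $Z$ conditioned on $A_j=b$. Circuits that sample these distributions can be built in time $k^{O(1)}$. Let $\Delta_j$ be the statistical distance between $P_{j,0}$ and $P_{j,1}$. The parties run the protocol of Theorem~\ref{thm:sd} on these two distributions, with error $2^{-k}$.

If $\Phi$ points to $j$, then $B$ has probability at least $2/3$ under $P_{j,1}$ and at most $1/3$ under $P_{j,0}$. So $\Delta_j \geq 1/3$, which gives the second item. For the first item, the bits of $A$ are independent, and therefore their mutual information with $Z$ satisfies
\[ \sum_{j \in [M]} \mathrm{I}(A_j;Z) \leq \mathrm{I}(A;Z) \leq \mathrm{H}(Z) \leq \frac{M}{400}+1 \leq \frac{M}{200} \]
for large $k$. Choose $j$ with $\mathrm{I}(A_j;Z) \leq 1/200$. This quantity is the average of the relative entropies of $P_{j,0}$ and $P_{j,1}$ with respect to their even mixture, from which each of them has distance $\Delta_j/2$. By Pinsker's inequality, $\mathrm{I}(A_j;Z) \geq \Delta_j^2/(2\ln 2)$. Hence $\Delta_j \leq \sqrt{(\ln 2)/100}<1/10$, as needed.
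\end{proof}

\subsection{Pruning by Hashing}

The list of prefixes will be too long to fit into a pointer, so we address its elements through a hash function. For $M \geq 2$ and $m=\lceil \log M \rceil$, an {\em affine hash} is a function $h:\{0,1\}^i \to [M]$ of the following form. It applies an affine map from $\mathbb{F}_2^i$ to $\mathbb{F}_2^m$, reads the result as an integer, reduces it modulo $M$, and adds one.

\begin{lemma}\label{lemma:hash}
Every set $\calL \subseteq \{0,1\}^i$ of size at least $4^m$ is mapped onto $[M]$ by some affine hash.
\end{lemma}

\begin{proof}
The values of a uniformly random affine map are uniform and pairwise independent. The number of elements of $\calL$ mapped to a fixed vector of $\mathbb{F}_2^m$ thus has mean $\mu=|\calL|/2^m \geq 2^m$ and variance smaller than $\mu$. By Chebyshev's inequality, it is zero with probability smaller than $1/\mu \leq 2^{-m}$. By the union bound, some affine map sends $\calL$ onto $\mathbb{F}_2^m$. Since $M \leq 2^m$, the corresponding hash is onto $[M]$.
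\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:store}]
Assume that one of the two compressions exists. We give a constant-round public-coin proof that a circuit $\varphi$ with $n$ inputs is unsatisfiable.

The verifier first runs the algorithm of Theorem~\ref{thm:vv} independently $O(n)$ times, with public coins. If $\varphi$ is unsatisfiable, then so are all the resulting circuits. Otherwise, with probability at least $0.9$, one of them has exactly one satisfying assignment. Let $s$ be a sufficiently large bound on their sizes, polynomial in the size of $\varphi$. Set $k=s^{2c}$, $M=M(k)$, and $m=\lceil \log M \rceil$.

For each of these circuits $\psi$, the prover sends a complete record of a run of the following process. Start with the set $\calL$ that contains only the empty string, and for $i=1,\ldots,n$ do the following.
\begin{enumerate}
\item Replace $\calL$ by $\{u0,u1 \mid u \in \calL\}$.
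\item While $|\calL| \geq 4^m$, choose an affine hash $h:\{0,1\}^i \to [M]$ that maps $\calL$ onto $[M]$, and choose an index $j \in [M]$. Remove from $\calL$ all strings $u$ with $h(u)=j$.
\end{enumerate}
Each removal step deletes at least one string, and $4^m=k^{O(1)}$, so the record has polynomial length. With a removal step we associate its index $j$ and the pointer
\[
\Phi(y)=\begin{cases} h(y_1,\ldots,y_i) & \text{if } y \text{ satisfies } \psi,\\ \bot & \text{otherwise.}\end{cases}
\]
Since $m=O(\log s)$, this pointer has size $s \cdot (\log s)^{O(1)} \leq s^2=k^{1/c}$.

The verifier checks that each record follows the process, and that no string in its final set satisfies the corresponding circuit $\psi$. The parties then run the protocol of Lemma~\ref{lemma:exclude} on the pairs $(\Phi,j)$ of all removal steps, in parallel and with independent coins. The verifier accepts if all checks and all executions succeed.

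Suppose that $\varphi$ is unsatisfiable. In every removal step, the prover takes a hash from Lemma~\ref{lemma:hash} and an index from the first item of Lemma~\ref{lemma:exclude}. All checks pass, and the verifier accepts with probability at least $1-k^{O(1)}2^{-k}$.

Suppose that $\varphi$ is satisfiable. With probability at least $0.9$, some circuit $\psi$ has a unique satisfying assignment $y$. If the record for $\psi$ passes the checks, then $y$ is missing from its final set, so some removal step deleted a prefix of $y$. The pointer of that step points to the index of that step. By the second item of Lemma~\ref{lemma:exclude}, the corresponding execution accepts with probability at most $2^{-k}$. The other executions use independent coins, so they do not help the prover. In total, the verifier accepts with probability at most $0.1+2^{-k}$.

Hence unsatisfiability lies in $\AM$, and $\NP \subseteq \coAM$.
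\end{proof}

\subsection{AND-Compositions and Randomized Compressions}

\begin{lemma}\label{lemma:andstores}
For every $\NP$-hard language $L$ and every positive integer $a$, both $\OR_a(L)$ and $\AND_a(L)$ store $s^a$ bits.
\end{lemma}

\begin{proof}
Given a pointer $\Phi$ and a table $A$, we form one statement for each $j \in [s^a]$. For $\OR_a(L)$, the statement is
\[ \text{``$A_j=1$, and there is an input $y$ with $\Phi(y)=j$.''} \]
For $\AND_a(L)$, it is
\[ \text{``$A_j=1$, or there is an input $y$ with $\Phi(y) \notin \{j,\bot\}$.''} \]
Each statement is expressed by the satisfiability of a circuit whose size is that of $\Phi$ plus $O(\log s)$. If $\Phi$ has size at most $s^{1/c}$ for a large enough constant $c$, then it reduces to an instance of $L$ of length at most $s$. These instances form $I(\Phi,A)$.

Suppose that $\Phi$ points to $j^*$. In both constructions, statement $j^*$ is true if and only if $A_{j^*}=1$. All other statements are false in the first construction and true in the second, so $I(\Phi,A)$ has the required answer.
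\end{proof}

Theorem~\ref{thm:and} follows by combining Lemma~\ref{lemma:cross}, Lemma~\ref{lemma:andstores}, and Theorem~\ref{thm:store}.

\section{Applications}\label{sec:app}

In this section, we build tables into satisfiability, independent set, and coloring instances.

\subsection{Satisfiability}

For $\eta \geq 2$, consider the Boolean relations
\[ \OR^{\eta}: \ x_1 \vee \cdots \vee x_\eta \qquad\text{and}\qquad \EQ^{\eta}: \ x_1 \vee \cdots \vee x_{\eta-1} \vee (u=v). \]
For a Boolean relation $S$, let $S$-\SAT{} be the following satisfiability problem with parameter $n$. An instance has $n$ variables, at most $n$ {\em control clauses} with at most three literals each, and any number of constraints that apply $S$ to variables.

We use two standard facts. A circuit of size $N$ can be described by $O(N)$ control clauses, with one variable for each wire. Also, if $N$ is a power of two, then $O(N)$ gates compute from the binary representation of an index $p^* \in [N]$ all the $N$ bits $[p^* \neq p]$, for $p \in [N]$.

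\begin{lemma}\label{lemma:sat}
For every $\eta \geq 2$, the following statements hold.
\begin{enumerate}
\item \SAT{} OR-cross-composes into $\OR^\eta$-\SAT{} with exponent $1/\eta$.
\item $\OR^\eta$-\SAT{} stores $\Omega(n^\eta)$ bits.
\item $\EQ^\eta$-\SAT{} stores $\Omega(n^\eta \log n)$ bits.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, call two strings equivalent if they have the same length. Given $t$ strings of length $s$, let $N \leq 2t^{1/\eta}$ be the smallest power of two with $N^\eta \geq t$. After repeating some strings, index them by $[N]^\eta$. The control clauses describe a circuit whose inputs are an index $a^* \in [N]^\eta$, a string $\sigma \in \{0,1\}^s$, and an assignment. They require that $\sigma$ encode a formula satisfied by this assignment. The circuit also computes, for all $i \in [\eta]$, $j \in [N]$, $p \in [s]$, and $b \in \{0,1\}$, the bits
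\[ x_{i,j}=[a^*_i \neq j] \qquad\text{and}\qquad x'_{j,p,b}=x_{\eta,j} \vee [\sigma_p=b]. \]
For every $a \in [N]^\eta$ and $p \in [s]$, add the constraint $x_{1,a_1} \vee \cdots \vee x_{\eta-1,a_{\eta-1}} \vee x'_{a_\eta,p,b}$, where $b$ is bit $p$ of string $a$. The constraints with $a \neq a^*$ hold automatically, and those with $a=a^*$ say that $\sigma$ equals string $a^*$. So the instance is satisfiable if and only if one of the strings is a satisfiable formula. Its parameter is $O(Ns)+s^{O(1)}$.

For the other two items, we allow pointers of size at most $\sqrt{n}$, and let $N=2^b$ be the largest power of two that is at most $n/K$, for a large constant $K$. In both constructions, the control clauses evaluate $\Phi$ on a free input $y$ and require that $\Phi(y) \neq \bot$. There will be $O(N+\sqrt{n})$ variables and control clauses, which is at most $n$ by the choice of $K$.

For the second item, let $M=N^\eta$, and identify $[M]$ with $[N]^\eta$. Write $a^*=\Phi(y)$, and compute the bits $x_{i,j}=[a^*_i \neq j]$. For every $a$ with $A_a=0$, add the constraint $x_{1,a_1} \vee \cdots \vee x_{\eta,a_\eta}$. This constraint fails exactly when $a=a^*$. Hence the instance is satisfiable if and only if some $y$ has $\Phi(y) \neq \bot$ and $A_{\Phi(y)}=1$.

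For the third item, let $M=N^\eta b$, and identify $[M]$ with $[N]^{\eta-1} \times [N] \times [b]$. For $a \in [N]^{\eta-1}$ and $p \in [N]$, collect $b$ bits of the table into the word $w(a,p)=(A_{a,p,z})_{z \in [b]}$. Write $(a^*,p^*,z^*)=\Phi(y)$. The circuit computes the bits $x_{i,j}=[a^*_i \neq j]$ and $[p^* \neq p]$. For each $w \in \{0,1\}^b$, it also computes the bit
\[ v_w=w_{z^*}=\bigvee_{z:\, w_z=1} [z^*=z]. \]
Given the $b$ bits $[z^*=z]$, each $v_w$ with $w \neq 0$ is obtained by one gate from the bit of a word with one fewer nonzero entry, so $O(N)$ gates suffice. Introduce new variables $u_1,\ldots,u_N$ and the control clauses $[p^* \neq p] \vee u_p$, which together say that $u_{p^*}$ is true. Finally, for all $a$ and $p$, add the constraint
\[ x_{1,a_1} \vee \cdots \vee x_{\eta-1,a_{\eta-1}} \vee (u_p=v_{w(a,p)}). \]
The constraints with $a \neq a^*$ hold automatically, and the others say that $u_p=A_{a^*,p,z^*}$ for every $p$. Again, the instance is satisfiable if and only if some $y$ has $\Phi(y) \neq \bot$ and $A_{\Phi(y)}=1$.
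\end{proof}

\begin{corollary}\label{cor:sat}
Let $\eta \geq 2$. Unless $\NP \subseteq \coAM$, the problem $\OR^\eta$-\SAT{} requires $\Omega(n^\eta)$ bits, and $\EQ^\eta$-\SAT{} requires $\Omega(n^\eta\log n)$ bits. Unless $\NP=\coNP$, neither has a compression of bit-size $O(n^{\eta-\eps})$ for any $\eps>0$.
\end{corollary}

\begin{proof}
Apply Theorems~\ref{thm:store} and~\ref{thm:cross} to Lemma~\ref{lemma:sat}. The last assertion passes from $\OR^\eta$ to $\EQ^\eta$, because the latter becomes the former when $v$ is a variable that a control clause forces to be true.
\end{proof}

For $d \geq 3$, every instance of $\OR^d$-\SAT{} is an instance of $d$-\SAT. This proves the first item of Theorem~\ref{thm:basic}, and also the lower bound of $n^{d-\eps}$ for $d$-\SAT{} under $\NP \neq \coNP$.

\subsection{Independent Set}

The second item of Theorem~\ref{thm:basic} follows from Theorem~\ref{thm:store} and the next lemma.

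\begin{lemma}\label{lemma:is}
\textsc{Independent Set}, parameterized by the number of vertices $n$, stores $(1-o(1))\binom{n}{2}$ bits.
\end{lemma}

\begin{proof}
Take $b=\lceil \log n \rceil$ disjoint blocks $V_1,\ldots,V_b$ of $N=\lfloor (n-n^{2/3})/b \rfloor$ vertices each. Identify the table positions with the pairs of vertices from different blocks. Their number is $M=\binom{b}{2}N^2=(1-o(1))\binom{n}{2}$.

Let $\Phi$ be a pointer of size at most $\sqrt{n}$. Construct a $3$-CNF formula $\psi$, with $O(\sqrt{n})$ variables and clauses, that evaluates $\Phi$ on a free input $y$ and requires $\Phi(y) \neq \bot$. For each $r \in [b]$, let it also compute a bit $e_r$, which says whether the pair $\Phi(y)$ has a vertex in $V_r$, and bits $z_{r,1},z_{r,2},\ldots$, which spell the index of that vertex in $V_r$ if it exists.

The vertex set of the graph is partitioned into the following cliques.
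\begin{itemize}
\item For each variable of $\psi$, there is a clique on two {\em literal vertices}, one for the variable and one for its negation.
\item For each clause of $\psi$, there is a clique with one vertex for each of its literals. This vertex is also adjacent to the literal vertex of the opposite literal.
\item For each $r \in [b]$, there is a clique on $V_r$ and one new vertex $o_r$. The vertex $o_r$ is adjacent to the literal vertex $e_r$. Each $v \in V_r$ is adjacent to the literal vertex $\neg e_r$ and, for every $i$, to the literal vertex of $z_{r,i}$ that disagrees with bit $i$ of the index of $v$.
\end{itemize}
In addition, two vertices from different blocks are adjacent if and only if their entry in the table is $0$. The graph has $bN+b+O(\sqrt{n}) \leq n$ vertices. We ask for an independent set with as many vertices as there are cliques in the partition.

Such a set takes one vertex from each clique. Its literal vertices define an assignment, and it can be extended to the clause cliques exactly when this assignment satisfies $\psi$. Given such an assignment, with input $y$, exactly one vertex of $V_r \cup \{o_r\}$ has no neighbor among the chosen literal vertices. It is the vertex of $\Phi(y)$ in $V_r$ if there is one, and $o_r$ otherwise. These forced choices are pairwise non-adjacent if and only if $A_{\Phi(y)}=1$. Hence the independent set exists if and only if some $y$ has $\Phi(y) \neq \bot$ and $A_{\Phi(y)}=1$.
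\end{proof}

\subsection{Coloring Problems}

We extend the notion of definability in~\cite{Hav26} from OR to arbitrary Boolean relations. Consider sets $D_1,\ldots,D_r \subseteq [q]$ of size one or two, and label the two colors in each set of size two as false and true. Every tuple in $D_1 \times \cdots \times D_r$ then corresponds to a Boolean tuple, indexed by the sets of size two. We say that $R \subseteq [q]^r$ {\em defines} a Boolean relation $S$ if, for some choice of the sets and labels and up to the order of the coordinates, the tuples of the product that lie in $R$ correspond exactly to those of $S$.

\begin{lemma}\label{lemma:tocol}
Let $q \geq 3$, and let $R \subseteq [q]^r$ be a permutation-invariant relation that defines $S$. Then $S$-\SAT{} has a linear-parameter transformation to $R$-\textsc{Constrained Coloring}, in which every tuple consists of distinct vertices.
\end{lemma}

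\begin{proof}
By Item~\ref{itm:lists} of Proposition~\ref{prop:known}, it suffices to build an instance of the list version. We forbid pairs of colors using Item~\ref{itm:gadget} of that proposition.

For each variable $x$, create a vertex with list $\{1,2\}$, whose color represents the value of $x$. For each $j$ with $|D_j|=2$, create a vertex $x^{(j)}$ with list $D_j$, and forbid the two pairs of colors under which it disagrees with the value of $x$. For each $j$ with $|D_j|=1$, create a single vertex with list $D_j$. For each control clause with $p \leq 3$ literals, create a vertex with list $[p]$, and for each $i \in [p]$, forbid it to have color $i$ while literal $i$ is false. Finally, turn each constraint into an $r$-tuple. In a coordinate $j$ with $|D_j|=2$, it has the vertex $x^{(j)}$ of the corresponding variable $x$, and in every other coordinate it has the single vertex of that coordinate.

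There are $O(n)$ vertices, since there are at most $n$ control clauses. An assignment extends to a proper list coloring exactly when it satisfies the control clauses. Under such a coloring, a tuple is mapped into $R$ exactly when its constraint is satisfied.
\end{proof}

The next lemma explains where the logarithmic factors come from. Its first item is Item~1 of~\cite[Lemma~4.2]{Hav26}.

\begin{lemma}\label{lemma:define}
Let $q \geq 3$, $d \leq q$, and $\eta=\eta(d,\ell,q)$.
\begin{enumerate}
\item If $\ell \geq 2$ and $q \geq d+2$, then $\URF_{d,\ell}^q$ defines $\OR^\eta$.
\item If $\eta<d\ell$, then $\URF_{d,\ell}^q$ defines $\EQ^\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, give entry $(i,j)$ the false color $i$, and the true color $d+1$ if $j=1$ and $d+2$ otherwise. The matrix with only false entries is not in the relation. Every other matrix contains $d+1$ or $d+2$, and this color is missing from one of the first two columns.

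For the second item, we are in the second or third case of the definition of $\eta$, and $d \geq 2$. The entries $(1,1)$ and $(2,1)$ play the roles of $u$ and $v$. Both have the false color $1$ and the true color $2$. All other entries with two colors are called {\em guards}, and a guard in row $i$ has the false color $i$. The entries $(i,1)$ with $i \geq 3$ are guards with the true color $1$. If one of them is true, then three entries of the first column lie in $\{1,2\}$. Hence the first column has distinct colors if and only if $u \neq v$ and all its guards are false, and then its set of colors is $[d]$.

It remains to define the columns $j \geq 2$.
\begin{itemize}
\item If $\eta=(d-1)\ell$, fix entry $(1,j)$ to the color $1$, and let the other entries be guards with the true color $1$. The total number of guards is $(d-2)+(d-1)(\ell-1)=\eta-1$.
\item If $\eta=d\ell-1$ and $q=d+1$, let all entries be guards with the true color $d+1$. The total number of guards is $(d-2)+d(\ell-1)=\eta-1$.
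\end{itemize}
In both cases, column $j$ has the set of colors $[d]$ if and only if all its guards are false. So a matrix lies outside $\URF_{d,\ell}^q$ if and only if all $\eta-1$ guards are false and $u \neq v$.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:col}]
The upper bound in Item~\ref{itm:hyper} is trivial, and the others are in Item~\ref{itm:upper} of Proposition~\ref{prop:known}. By Corollary~\ref{cor:sat}, it suffices to give a linear-parameter transformation from $\OR^\eta$-\SAT{} when $g$ is an $\eta$th power, and from $\EQ^\eta$-\SAT{} when $g$ is an $\eta$th power times a logarithm.

For Item~\ref{itm:urfc}, Lemmas~\ref{lemma:tocol} and~\ref{lemma:define} cover all cases except $\ell=1$ and $d \leq 2$, where $g=n^2$. In that case, note that the non-equality relation defines $\OR^2$ through the sets $\{1,2\}$ and $\{1,3\}$, with $1$ as the false color. Lemma~\ref{lemma:tocol} then gives a transformation to ordinary $q$-\textsc{Coloring}, which is the special case of our problem with no tuples.

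Item~\ref{itm:hyper} follows from Item~\ref{itm:red} of Proposition~\ref{prop:known}, because $\eta(1,\ell,q)=\ell$ for $\ell \geq 2$.

For Item~\ref{itm:cliques}, use Item~\ref{itm:red} of Proposition~\ref{prop:known} with an $\ell$ that attains the maximum $\rho$. This gives the bound $k^\rho$ in all cases. If $\tau=1$, the maximum is attained by $(d,\ell)=(q,1)$, with $\rho=q-1$. If $\tau=2$ or $\tau=q=3$, it is attained by $(d,\ell)=(q-1,2)$, with $\rho=2q-3$. In these cases $\rho<d\ell$, so we obtain the additional logarithmic factor.
\end{proof}

\section{Concluding Remarks}\label{sec:conclude}

We have shown that the lower bounds from deterministic OR-compositions need only the assumption $\NP \neq \coNP$, and that under $\NP \nsubseteq \coAM$ the kernel bit-size of several problems can be determined up to a constant factor. We have not reached the assumption $\mathsf{P} \neq \NP$. The algorithm in the proof of Theorem~\ref{thm:or} uses nondeterminism only to find collisions, but we see no way to find them efficiently. We also do not know whether Theorem~\ref{thm:store}, or the deterministic AND case of Theorem~\ref{thm:and}, holds under $\NP \neq \coNP$. For deterministic compressions, the only use of randomness in their proofs is the isolation of a witness.

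Our results do not cover co-nondeterministic compositions or the oracle communication protocols of~\cite{DvM14}. For the latter there is a clear obstacle. If $\NP \subseteq \mathsf{P/poly}$, then the oracle can send a small circuit for satisfiability, which gives a protocol of logarithmic cost. Extending Theorem~\ref{thm:or} to protocols would therefore prove that $\NP \subseteq \mathsf{P/poly}$ implies $\NP=\coNP$.

Finally, it would be interesting to know which other logarithmic factors in known kernels are necessary. A natural case, not covered by Theorem~\ref{thm:col}, is the $2$-\textsc{Coloring} problem on $\ell$-uniform hypergraphs, for which the known kernel has $O(n^{\ell-1}\log n)$ bits (see~\cite{Hav26}).

\begin{thebibliography}{99}\small

\bibitem{AH91} W.~Aiello and J.~H{\aa}stad. Statistical zero-knowledge languages can be recognized in two rounds. {\em J. Comput. Syst. Sci.}, 42(3), 1991.

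\bibitem{BM88} L.~Babai and S.~Moran. Arthur-Merlin games: A randomized proof system, and a hierarchy of complexity classes. {\em J. Comput. Syst. Sci.}, 36(2), 1988.

\bibitem{Ber78} P.~Berman. Relationship between density and deterministic complexity of NP-complete languages. In {\em ICALP}, 1978.

\bibitem{BDFH09} H.~L. Bodlaender, R.~G. Downey, M.~R. Fellows, and D.~Hermelin. On problems without polynomial kernels. {\em J. Comput. Syst. Sci.}, 75(8), 2009.

\bibitem{BJK14} H.~L. Bodlaender, B.~M.~P. Jansen, and S.~Kratsch. Kernelization lower bounds by cross-composition. {\em SIAM J. Discrete Math.}, 28(1), 2014.

\bibitem{CFM11} Y.~Chen, J.~Flum, and M.~M{\"u}ller. Lower bounds for kernelizations and other preprocessing procedures. {\em Theory Comput. Syst.}, 48(4), 2011.

\bibitem{Dell16} H.~Dell. AND-compression of NP-complete problems: Streamlined proof and minor observations. {\em Algorithmica}, 75(2), 2016.

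\bibitem{DM12} H.~Dell and D.~Marx. Kernelization of packing problems. In {\em SODA}, 2012.

\bibitem{DvM14} H.~Dell and D.~van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. {\em J. ACM}, 61(4), 2014.

\bibitem{DLS14} M.~Dom, D.~Lokshtanov, and S.~Saurabh. Kernelization lower bounds through colors and IDs. {\em ACM Trans. Algorithms}, 11(2), 2014.

\bibitem{Dru15} A.~Drucker. New limits to classical and quantum instance compression. {\em SIAM J. Comput.}, 44(5), 2015.

\bibitem{FFHKMN20} H.~Fernau, T.~Fluschnik, D.~Hermelin, A.~Krebs, H.~Molter, and R.~Niedermeier. Diminishable parameterized problems and strict polynomial kernelization. {\em Computability}, 9(1), 2020.

\bibitem{FLSZ19} F.~V. Fomin, D.~Lokshtanov, S.~Saurabh, and M.~Zehavi. {\em Kernelization: Theory of Parameterized Preprocessing}. Cambridge University Press, 2019.

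\bibitem{For87} L.~Fortnow. The complexity of perfect zero-knowledge. In {\em STOC}, 1987.

\bibitem{FS11} L.~Fortnow and R.~Santhanam. Infeasibility of instance compression and succinct PCPs for NP. {\em J. Comput. Syst. Sci.}, 77(1), 2011. Preliminary version in STOC 2008.

\bibitem{For79} S.~Fortune. A note on sparse complete sets. {\em SIAM J. Comput.}, 8(3), 1979.

\bibitem{HN10} D.~Harnik and M.~Naor. On the compressibility of NP instances and cryptographic applications. {\em SIAM J. Comput.}, 39(5), 2010.

\bibitem{Hav26} I.~Haviv. Kernelization bounds for constrained coloring. In {\em MFCS}, 2026. arXiv:2604.21531.

\bibitem{HW12} D.~Hermelin and X.~Wu. Weak compositions and their applications to polynomial lower bounds for kernelization. In {\em SODA}, 2012.

\bibitem{JK13} B.~M.~P. Jansen and S.~Kratsch. Data reduction for graph coloring problems. {\em Inf. Comput.}, 231, 2013.

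\bibitem{JP19} B.~M.~P. Jansen and A.~Pieterse. Optimal data reduction for graph coloring using low-degree polynomials. {\em Algorithmica}, 81(10), 2019.

\bibitem{SV03} A.~Sahai and S.~Vadhan. A complete problem for statistical zero knowledge. {\em J. ACM}, 50(2), 2003.

\bibitem{Sel79} A.~L. Selman. P-selective sets, tally languages, and the behavior of polynomial time reducibilities on NP. {\em Math. Syst. Theory}, 13, 1979.

\bibitem{Siv99} D.~Sivakumar. On membership comparable sets. {\em J. Comput. Syst. Sci.}, 59(2), 1999.

\bibitem{VV86} L.~G. Valiant and V.~V. Vazirani. NP is as easy as detecting unique solutions. {\em Theor. Comput. Sci.}, 47, 1986.

\end{thebibliography}

\end{document}
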